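# Proactive Release and the Square-Root Law of Delay in Multihop Data Networks

Claude

*Autonomous unpublished manuscript*

**Abstract**—We study how the delay of an optimally scheduled packet network depends on the length of its routes. Packets arrive as Poisson processes, follow fixed routes of at most $d$ links, and load each link to at most $\rho<1$. Product-form theory gives a mean delay of $O(d/(1-\rho))$, while the elementary lower bound is $\Omega(d+1/(1-\rho))$. In heavy traffic these bounds are a factor of $d$ apart. We show that the correct dependence on $d$ is the square root, up to logarithmic factors.

Our policies use the demand statistics to serve portions of the traffic before they are due. As $\rho\to1$, every network admits a mean delay of $O(\sqrt{d\log 2d}/(1-\rho))$. On an explicit network, every policy incurs $\Omega(d+\sqrt d/(1-\rho))$. We also give a bound that holds at every load and does not depend on the size of the network. It matches the lower bound, up to logarithmic factors, whenever $d\le 1/(1-\rho)$.

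## I. Introduction

Data networks operate ever closer to capacity, and their packets cross long chains of links. Both trends add to delay. A single link with load $\rho$ delays a packet by order $1/(1-\rho)$ slots, and a route of $d$ links takes at least $d$ slots. How these two effects combine under the best possible scheduling has remained open.

The standard answer is that they multiply. In a product-form network, a packet pays $1/(1-\rho)$ at every hop [2]. Stamoulis and Tsitsiklis [3] proved an $O(d/(1-\rho))$ bound for greedy routing in hypercubes and butterflies, and a lower bound of order $d+1/(1-\rho)$. The upper bound was extended in [4], and it is attained on arbitrary routes by emulating a product-form network [5], [6]. To our knowledge, neither bound has been improved for general networks in heavy traffic.

A second line of work starts from the theorem of Leighton, Maggs and Rao [7] that congestion and route length contribute additively in static routing. Its dynamic versions [8], [9] treat $1-\rho$ as a constant. The dependence on $1-\rho$ has been studied closely for input-queued switches [11]–[13]. There, however, each packet needs only two resources, so the role of $d$ does not arise.

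Our policies resemble the proactive service of Tadrous, Eryilmaz and El Gamal [1]. They showed that a provider who knows the statistical demand profile can flatten its load by sending portions of requests before they are due. We flatten the load on all links of a route at once. The profile drives a virtual network whose link loads are flat. In that network, the delay is a sum of $d$ independent terms. By serving real packets ahead of it, we pay for the fluctuation of this sum instead of its mean. Our contributions are as follows.

- In Sections II and III, we describe the model, define the heavy-traffic constant $\kappa(d)$, and construct the virtual network.
- In Section IV, we prove that $c\sqrt d\le\kappa(d)\le C\sqrt{d\log 2d}$. The lower bound holds even for policies that know all future arrivals.
- In Section V, we show that every network, at every load, admits a mean delay of order $\sqrt d/(1-\rho)+d/\sqrt{1-\rho}$, up to logarithmic factors in $d/(1-\rho)$.

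Several ingredients are borrowed. The virtual network of Section IV is the store-and-forward allocation [10], which was used for scheduling in [11]. The priority rule of Lemma 2 and its analysis follow Gamarnik [14]. The hierarchy of waiting times in Section V is modeled on [7], and the rounding combines [15] with the bit-by-bit method of [16]. The lower bound uses two devices from discrepancy theory: Hadamard matrices [17] and Gaussian measure estimates [18].

## II. System Model

**Links and routes:** The network is a finite directed multigraph with link set $\mathcal V$. Each flow $f$ in a finite set $\mathcal F$ follows a fixed path of at most $d$ distinct links. We write $v\in f$ if link $v$ lies on this path, and $h(f,v)$ for its position. The same notation applies to individual packets.

**Demand profile:** Packets of flow $f$ arrive as a Poisson process of rate $\lambda_f>0$, independently across flows. We set
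$$\Lambda=\sum_f\lambda_f,\qquad \rho_v=\sum_{f\ni v}\lambda_f,\qquad \rho=\max_v\rho_v<1,\qquad \varepsilon=1-\rho .$$

**Scheduling policies:** Slot $t$ is the interval $[t,t+1)$. In each slot, a link carries at most one packet and a packet crosses at most one link. Buffers are unlimited, and no packet is dropped or rerouted. A policy is centralized and may be randomized. It knows the routes and rates, but only past arrivals.

**Incurred delay:** The network starts empty, and $n(t)$ counts its packets at integer time $t$, including those waiting at their sources. In accordance with Little's law, the mean delay of a policy is
$$D=\limsup_{\tau\to\infty}\frac1{\Lambda\tau}\sum_{t<\tau}\mathbb E\,n(t).$$
The infimum over policies is $D^*$. Throughout, $c$ and $C$ denote positive absolute constants.

## III. Problem Formulation

### A. The Heavy-Traffic Constant

Fix a network and a profile $\lambda^*$ whose largest link load is $1$, and let $\lambda=\rho\lambda^*$. We seek
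$$\kappa(d)=\sup\ \limsup_{\rho\to1}\,(1-\rho)D^*,$$
where the supremum is over all networks and profiles with routes of at most $d$ links. The bounds recalled above give $c\le\kappa(d)\le Cd$.

### B. A Virtual Network

Let $y$ be a random vector, and let $z_f(y)>0$ be given functions. Conditionally on $y$, let the $Q_f$ be independent Poisson variables with means $\lambda_fz_f$. Denote the law of $Q$ by $\pi$. The posterior density of $y$ given $Q=q$ is proportional to its prior density times
$$F_q(y)=\prod_f e^{-\lambda_fz_f}z_f^{q_f}.$$
Define the service rates
$$\phi_f(q)=q_f\,\mathbb E[1/z_f\mid Q=q],$$
with $\phi_f(q)=0$ when $q_f=0$. In the *virtual network*, jobs of flow $f$ arrive at rate $\lambda_f$, and each departs at rate $\phi_f(Q)/Q_f$.

**Lemma 1.** *The chain $Q(t)$ is reversible with respect to $\pi$. In stationarity, its departure streams are independent Poisson processes with rates $\lambda_f$, and for every $g\ge0$,*
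$$\mathbb E[\phi_f(Q)g(Q)]=\lambda_f\,\mathbb E[g(Q+\mathbf 1_f)].\tag{1}$$

*Proof.* We have $\pi(q)=\mathbb E[F_q(y)]\prod_f\lambda_f^{q_f}/q_f!$ and $F_q/z_f=F_{q-\mathbf 1_f}$. Hence $\pi(q)\phi_f(q)=\lambda_f\pi(q-\mathbf 1_f)$, which gives detailed balance and (1). The chain cannot explode, since every departure removes an initial job or an arrival. Time reversal exchanges arrivals and departures. ∎

## IV. Proactive Release

### A. Upper Bound

Let the $y_v$ be independent exponential variables with rates $\gamma_v=(1-\rho_v)/2$, and let $z_f=\sum_{v\in f}y_v$. Start the virtual network with fictitious jobs drawn from $\pi$, and feed it with copies of the real arrivals. Let $\mathcal A$ denote the whole arrival history, and set
$$x_f(t)=\mathbb E[\phi_f(Q(t))\mid\mathcal A]+\varepsilon\lambda_f/2 .$$
This rate depends only on the arrivals up to time $t$.

**Definition 1 (Policy A).** Each flow $f$ has a fluid queue at its source. The queue receives one unit per arriving packet and drains at rate $x_f(t)$ while nonempty. Its content is $b_f(t)$. The $k$-th packet of the flow is *released* when $k$ units have drained. In each slot, every link carries a waiting released packet with the smallest hop index, if there is one.

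In heavy traffic, the virtual backlog of a flow is close to $\lambda_fz_f$. The sum $z_f$ has mean of order $d/\varepsilon$, but standard deviation of order only $\sqrt d/\varepsilon$. Most of the backlog is therefore a permanent stock. Policy A lets real packets use the service intended for this stock, so they leave well before their virtual copies are due.

**Lemma 2.** *Under Policy A, $\sum_{f\ni v}x_f(t)\le1$ for all $v$ and $t$. The number of released packets in the network never exceeds a constant that depends only on the routes.*

*Proof.* See Appendix A. ∎

**Lemma 3.** *Fix the network and $\lambda^*$. For all $\rho$ sufficiently close to $1$ and all $t$,*
$$\sum_f\mathbb E\,b_f(t)\le C\Lambda\sqrt{d\log 2d}\,/\varepsilon .$$

*Proof.* See Appendix B. ∎

### B. Lower Bound

**Definition 2 (Ladder network).** Let $N$ be the power of two with $d<N\le2d$. Let $H$ consist of $d$ nonconstant rows of the $N\times N$ Sylvester–Hadamard matrix. The nodes are $0,\dots,d$, and nodes $k-1$ and $k$ are joined by two links, $(k,+1)$ and $(k,-1)$. There are $N$ flows, each of rate $2\rho/N$. At hop $k$, flow $f$ uses link $(k,H_{kf})$.

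Each row of $H$ is balanced, so every link has load $\rho$.

**Lemma 4.** *On the ladder network with $\rho\ge1/2$, every policy has $D\ge c\,(d+\sqrt d/\varepsilon)$, even if it knows all future arrivals.*

*Proof.* See Appendix C. ∎

### C. Asymptotic Analysis

**Theorem 1 (Square-root law).** *For every $d\ge1$,*
$$c\sqrt d\ \le\ \kappa(d)\ \le\ C\sqrt{d\log 2d}.$$

*Proof.* The lower bound is Lemma 4. Under Policy A, at most $b_f(t)+1$ packets of flow $f$ are unreleased at time $t$. Lemmas 2 and 3 therefore give $D\le C\sqrt{d\log 2d}/\varepsilon+O(1)$, where the last term depends on the network but not on $\varepsilon$. ∎

**Remark 1.** Theorem 1 fixes the network before letting $\rho\to1$. It is not informative at a fixed load when there are very many flows with tiny rates. The next section removes this restriction.

## V. Proactive Reservation at Any Load

We now hold every packet briefly, so that it is known in advance. We then split it into portions that flatten the load of every link, and round the portions to a reservation along the route.

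In this section, we decrease $\varepsilon$ and increase $d$ so that $\rho\le1-2\varepsilon$, both $d$ and $1/\varepsilon$ are powers of two, and $L=\log_2(d/\varepsilon)$ exceeds a large absolute constant. This affects only constants. A quantity is *negligible* if it is at most $e^{-cL^2}$. We write $\eta$ for such a quantity, and note that factors $2^{O(L)}$ can be absorbed into it.

### A. The Timetable

Let $i_1=\log_2d$ and $i_0=\min\{i_1,\log_2(1/\varepsilon)\}$. For $i_0\le i\le i_1$, cut every route into *level-$i$ segments*, consisting of the hops in $(j2^i,(j+1)2^i]$ for $j\ge0$. Set
$$\sigma_i=L^22^{i/2},\qquad \sigma=\sigma_{i_0},\qquad \delta=\lfloor\sigma\rfloor+1 .$$
For $i_0\le i<i_1$, let $w_i$ be the least power of two with $w_i\ge L^2\sigma_{i+1}/\varepsilon$. Sums over $i$ below refer to this range. Define
$$o_1=0,\qquad o_{h+1}=o_h+\delta+\sum_{i:\,2^i\mid h}w_i,\qquad M=o_d+\delta+\sum_iw_i .$$
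Then $M=d\delta+\sum_i(d/2^i)w_i\le CL^4d/\sqrt\varepsilon$.

A *reservation* for packet $a$ consists of a start slot $s_a$ and a jitter in $\{0,\dots,w_i-1\}$ for each of its level-$i$ segments, $i<i_1$. Its *nominal time* $t_{a,h}$ at hop $h$ is $s_a+o_h$ plus the jitters of the segments containing $h$. By construction,
$$t_{a,h+1}\ge t_{a,h}+\delta,\qquad s_a\le t_{a,h}\le s_a+M-\delta.\tag{2}$$

Let $Z=L^3\sqrt d/\varepsilon$, and let $W$ be the least power of two with $W\ge L^2Z+(L+2)M$. Thus
$$W\le CL^5\big(\sqrt d/\varepsilon+d/\sqrt\varepsilon\big)\le2^{2L}.\tag{3}$$

Time is divided into *frames* of length $T=2W/\varepsilon$, which are planned independently. Within a frame, we multiply the arrival times, measured from its start, by $1-\varepsilon$. On this *frame clock*, the arrivals are Poisson on $[0,T-2W)$ and all link loads are at most $1-\varepsilon$. Lemmas 5 and 6 use this clock and these rates. *Batch* $b$ consists of the packets arriving in $[bW,(b+1)W)$.

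### B. Flattening the Load

**Lemma 5.** *Each packet $a$ of each batch $b$ can be given portions $p_a(s)\ge0$, for integers $bW\le s\le(b+2)W-M$. They are multiples of $2^{-L^2}$, sum to at most $1$, and have the following properties.*

1. *They are determined by the arrivals before time $(b+2)W$.*
2. *For every link $v$ and slot $t$, we always have $\sum_{a\ni v}p_a(t-o_{h(a,v)})\le1-\varepsilon/2$.*
3. *For every flow $f$, the expected sum of $1-\sum_sp_a(s)$ over its packets in the frame is at most $\eta\lambda_fT$.*

*Proof.* See Appendix D. ∎

### C. Rounding the Portions

**Lemma 6.** *Each packet can be either* diverted *or given a reservation with $p_a(s_a)>0$, so that the following hold.*

1. *The decisions for batch $b$ use only the arrivals before time $(b+4)W$.*
2. *At every link, every interval $I$ of slots contains at most $|I|+\sigma$ nominal times of packets that are not diverted.*
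3. *Given the arrivals, packet $a$ is diverted with probability at most $1-\sum_sp_a(s)+\eta$.*

*Proof.* See Appendix E. ∎

### D. The Resulting Delay

**Definition 3 (Policy B).** Slot $t$ on the clock of frame $k$ is executed in real slot $kT+6W+t$. Each link carries the reserved packets in the order of their nominal times, as early as possible but never before those times. Diverted packets wait at their sources. In the real slots $[(k+1)T+5W,\,(k+1)T+6W)$, the policy delivers a maximal set of diverted packets with link-disjoint routes, chosen from frames $0,\dots,k$.

**Theorem 2 (Delay at any load).** *For every network with routes of at most $d$ links and every $\rho<1$, Policy B achieves*
$$D\le C\left(\frac{\sqrt d}{1-\rho}+\frac d{\sqrt{1-\rho}}\right)\log^5\frac{2d}{1-\rho}.$$

*Proof.* See Appendix F. ∎

Together with Lemma 4, this gives the following.

**Corollary 1.** *If $\rho\ge1/2$ and $d\le1/(1-\rho)$, then the supremum of $D^*$ over all networks and profiles with these parameters is $\sqrt d/(1-\rho)$, up to a factor $O(\log^5(1/(1-\rho)))$.*

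## VI. Illustrating Examples

**Ladder and hypercube:** On the ladder network, processor sharing at every link gives a mean delay of $d/(1-\rho)$. By Theorem 1, this is suboptimal in heavy traffic by a factor of at least $c\sqrt{d/\log 2d}$. On the $d$-dimensional hypercube with the routes of [3], Policy A replaces the bound $O(d/(1-\rho))$ by $O(\sqrt{d\log 2d}/(1-\rho))$ as $\rho\to1$. We claim no matching lower bound for the hypercube.

**Bandwidth sharing:** Suppose that unit-size files need all links of their routes simultaneously, at divisible rates. By Lemma 2, the rates $x_f$ are feasible in this model. Lemma 3 then gives a mean transfer time of $O(\sqrt{d\log 2d}/(1-\rho))$ in heavy traffic. The store-and-forward allocation gives $\sum_{v\in f}1/(1-\rho_v)$ [10].

## VII. Conclusion

We have shown that the worst-case optimal heavy-traffic delay of a multihop network grows as the square root of the route length, up to a factor $\sqrt{\log 2d}$. The gain over the product-form bound comes from serving packets ahead of a flat schedule built from the demand profile. Up to logarithms, the same law holds for networks of any size whenever $d\le1/(1-\rho)$.

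Three questions remain. We have not removed the factor $\sqrt{\log 2d}$. For $d$ much larger than $1/(1-\rho)$, Theorem 2 improves the per-hop delay to about $(1-\rho)^{-1/2}$, but does not match the lower bound. Finally, our policies are centralized and use conditional expectations, and we make no claim about their computational cost.

## Appendix A: Proof of Lemma 2

We have $\partial F_q/\partial y_v=F_q\cdot(\sum_{f\ni v}q_f/z_f-\rho_v)$. Integration by parts, whose boundary term is nonpositive, gives
$$\int_0^\infty e^{-\gamma_vy_v}\frac{\partial F_q}{\partial y_v}\,dy_v\le\gamma_v\int_0^\infty e^{-\gamma_vy_v}F_q\,dy_v .$$
Integrating over the other coordinates and normalizing yields $\sum_{f\ni v}\phi_f(q)\le\rho_v+\gamma_v$. Hence $\sum_{f\ni v}x_f\le(1+\rho_v+\varepsilon)/2\le1$.

It follows that at most $t-s+|\mathcal F|$ packets using $v$ are released during $(s,t]$. We show by induction that the number of released packets whose next hop has index at most $h$ is bounded by a constant $m_h$, starting from $m_0=0$.

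Fix $v$ and an integer time $t$, and consider the packets that use $v$ as one of their first $h$ hops. Let $s\le t$ be the last integer time at which no released packet of this kind was waiting for $v$. Link $v$ carries such a packet in each of the slots $s+1,\dots,t-1$. Any such packet that reaches $v$ during $(s,t]$ either was released during $(s,t]$, or had next hop index at most $h-1$ at time $s$. So at most $|\mathcal F|+1+m_{h-1}$ of them wait for $v$ at time $t$. We may take $m_h=|\mathcal V|(|\mathcal F|+1+m_{h-1})$. ∎

## Appendix B: Proof of Lemma 3

Here the constants in $O(\cdot)$ may depend on the network and $\lambda^*$, while $C$ remains absolute. We take $\varepsilon\le1/2$ sufficiently small.

***Step 1: Reduction to the virtual network.*** Let $A_f(s,t]$ count the arrivals of flow $f$, and put $m(t)=\mathbb E[Q_f(t)\mid\mathcal A]$. Given $\mathcal A$, departures still occur at rate $\phi_f(Q)$. Therefore
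$$m(t)-m(s)=A_f(s,t]-\int_s^t\mathbb E[\phi_f(Q(r))\mid\mathcal A]\,dr .$$
The reflection formula for a fluid queue now gives
$$b_f(t)=\sup_{0\le s\le t}\big[m(t)-m(s)-\varepsilon\lambda_f(t-s)/2\big].$$
By Jensen's inequality and reversibility,
$$\frac{\mathbb E\,b_f(t)}{\lambda_f}\le\mathbb E\sup_{r\ge0}\left[\frac{Q_f(0)-Q_f(r)}{\lambda_f}-\frac{\varepsilon r}2\right].\tag{4}$$

Let $\mathcal C$ be the set of links with load $1$ under $\lambda^*$. Let $R$ be the $\mathcal C\times\mathcal F$ incidence matrix, with columns $u_f$. Put
$$G=\operatorname{diag}(\lambda^*),\qquad\Sigma=RGR^{\mathsf T},\qquad P=GR^{\mathsf T}\Sigma^+R,\qquad\tau_f=u_f^{\mathsf T}\Sigma^+u_f,$$
where $\Sigma^+$ is the pseudoinverse. Since $R$ and $\Sigma$ have the same range,
$$PGR^{\mathsf T}=GR^{\mathsf T},\qquad\sum_eP_{fe}^2\lambda_e^*=(\lambda_f^*)^2\tau_f,\qquad\sum_f\lambda_f^*\tau_f\le|\mathcal C|\le d\sum_f\lambda_f^*.\tag{5}$$

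Fix $f$, and set $\Delta=(\varepsilon(1+\tau_f))^{-2}$ and $\beta=\varepsilon\Delta/4$. For $k\ge0$, define
$$X_k=\frac{\mathbb EQ_f-Q_f(k\Delta)}{\lambda_f},\qquad\omega_k=\sup_{k\Delta\le r\le(k+1)\Delta}\frac{|Q_f(r)-Q_f(k\Delta)|}{\lambda_f}.$$
The right side of (4) is at most
$$\mathbb E\sup_k(X_k-\beta k)+\mathbb E\sup_k(\omega_k-\beta k).\tag{6}$$

***Step 2: The first term of (6).*** For $\theta\ge0$,
$$\mathbb Ee^{-\theta Q_f}=\prod_{v\in f}\big(1+\lambda_f(1-e^{-\theta})/\gamma_v\big)^{-1}.$$
Use $\log(1+x)\ge x-x^2/2$ and $\theta-\theta^2/2\le1-e^{-\theta}\le\theta$. This gives $\mathbb Ee^{\theta X_k}\le e^{\theta^2s^2/2}$, where
$$s^2=\sum_{v\in f}\gamma_v^{-2}+\mathbb Ez_f/\lambda_f\le4d/\varepsilon^2+O(1/\varepsilon)\le5d/\varepsilon^2 .$$
Consequently, for $\theta>0$,
$$\mathbb E\sup_k(X_k-\beta k)\le\frac1\theta\log\sum_k\mathbb Ee^{\theta(X_k-\beta k)}\le\frac{\theta s^2}2+\frac1\theta\log\Big(1+\frac1{\theta\beta}\Big).$$
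With $\ell=\log2d$ and $\theta=\varepsilon\sqrt{\ell/d}$, this is at most
$$C\varepsilon^{-1}\sqrt{d/\ell}\,\big(\ell+\log(1+\tau_f)\big).\tag{7}$$

***Step 3: The second term of (6).*** In stationarity, $Q=\rho GR^{\mathsf T}y_{\mathcal C}+\zeta$, where
$$\zeta_f=(Q_f-\lambda_fz_f)+\lambda_f\sum_{v\in f\setminus\mathcal C}y_v .$$
The rates $\gamma_v$ outside $\mathcal C$ are bounded away from zero. By the moments of the Poisson law, $\zeta$ therefore has $L^8$ norm $O(\varepsilon^{-1/2})$. By (5), so does $(I-P)Q=(I-P)\zeta$.

An interval of length $\Delta$ contains $O(\varepsilon^{-2})$ unit-spaced points. Between consecutive points, the numbers of arrivals and departures are Poisson with mean $O(1)$, by Lemma 1. Summing eighth moments shows that the supremum of $|(I-P)Q|$ over the interval has $L^8$ norm $O(\varepsilon^{-3/4})$.

By Lemma 1 and (5), the increments of $(PQ)_f$ are the difference of two compensated compound Poisson processes. Each has variance $\rho(\lambda_f^*)^2\tau_f$ and fourth cumulant $O(1)$ per unit time. Applying Doob's inequality to each separately, we obtain
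$$\|\omega_k\|_4\le C\sqrt{\tau_f\Delta}+O(\varepsilon^{-3/4})\le\frac{C}{\varepsilon\sqrt{1+\tau_f}} .$$
The $\omega_k$ are identically distributed. With $a=1/\varepsilon$, it follows that
$$\mathbb E\sup_k(\omega_k-\beta k)\le a+\sum_k\mathbb E(\omega_0-a-\beta k)^+\le a+\mathbb E\omega_0^4\Big(\frac1{a^3}+\frac1{2\beta a^2}\Big)\le\frac C\varepsilon.\tag{8}$$

Finally, average (7) and (8) with weights $\lambda_f/\Lambda$. By (5) and concavity, the average of $\log(1+\tau_f)$ is at most $\log(1+d)\le\ell$. ∎

## Appendix C: Proof of Lemma 4

Let $\mathcal K$ be the set of $\alpha\in[-1,1]^d$ such that
$$\Big|\sum_{k\ge j}\alpha_kH_{kf}\Big|\le2\sqrt d\quad\text{for all }j\text{ and }f.$$
On $\mathbb R^N$, define the seminorm $\|\xi\|=\max_{\alpha\in\mathcal K}\langle\alpha,H\xi\rangle$. It vanishes on constant vectors, and $\|\xi\|\le2\sqrt d\sum_f|\xi_f|$.

***Step 1: A constraint on every policy.*** Fix an integer $T\ge1$. Let $A_f$ count the arrivals of flow $f$ in $(t,t+T]$. Let $U_{fk}(t)$ count the packets of flow $f$ that have arrived by time $t$ but have not completed hop $k$. Link $(k,s)$ carries at most $T$ packets in this window, so
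$$\sum_{f:\,H_{kf}=s}\big(A_f-U_{fk}(t+T)+U_{fk}(t)\big)\le T .$$
For $\alpha\in\mathcal K$, multiply by $1+s\alpha_k\ge0$ and sum over $k$ and $s$. A packet of flow $f$ whose next hop is $j$ contributes $\sum_{k\ge j}\alpha_kH_{kf}$ to $\sum_{f,k}\alpha_kH_{kf}U_{fk}$. Writing $V=\sum_{f,k}U_{fk}\le d\,n$ and maximizing over $\alpha$, we get
$$d\sum_fA_f+\|A\|\le2dT+V(t+T)-V(t)+2\sqrt d\,\big(n(t)+n(t+T)\big).$$

Assume $D<\infty$, take expectations, and average over $t<\tau$. The terms in $V$ telescope to at most $(d/\tau)\sum_{\tau\le t<\tau+T}\mathbb En(t)$, which tends to zero along a subsequence. Since $\Lambda=2\rho\le2$,
$$\mathbb E\|A\|\le2\varepsilon dT+8\sqrt d\,D.\tag{9}$$

***Step 2: A lower bound on $\mathbb E\|A\|$.*** We use two published facts about a standard Gaussian vector $g\in\mathbb R^d$ with law $\mu$.

- *Gaussian correlation* [19]: $\mu(K_1\cap K_2)\ge\mu(K_1)\mu(K_2)$ for closed convex sets symmetric about the origin.
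- *Urysohn's inequality* [20]: for a convex body $K$, $\mathbb E\max_{\alpha\in K}\langle\alpha,g\rangle\ge\mathbb E|g|\,(\operatorname{vol}K/\operatorname{vol}B_2^d)^{1/d}$.

The cube has measure at least $(2/3)^d$. By Kolmogorov's maximal inequality, the constraints of one flow hold with probability at least $3/4$. Hence $\mu(\mathcal K)\ge(3/8)^d$, and $\operatorname{vol}\mathcal K\ge(2\pi)^{d/2}(3/8)^d$. Also $\operatorname{vol}B_2^d\le(2\pi e/d)^{d/2}$ and $\mathbb E|g|\ge\sqrt{d/2}$. Thus $\mathbb E\max_{\alpha\in\mathcal K}\langle\alpha,g\rangle\ge d/7$.

For a standard Gaussian $\xi\in\mathbb R^N$, the vector $H\xi$ has the law of $\sqrt N g$. So $\mathbb E\|\xi\|\ge d^{3/2}/7$. The coordinates with $|\xi_f|>4$ contribute at most
$$2\sqrt d\,N\,\mathbb E\big[|\xi_1|;\,|\xi_1|>4\big]\le0.002\,d^{3/2}.$$
By convexity and symmetry, the other coordinates contribute at most $4\,\mathbb E\|\chi\|$, where $\chi$ is a vector of independent uniform signs. Hence $\mathbb E\|\chi\|\ge d^{3/2}/30$.

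Now let $T\ge2d$. The $A_f$ are independent Poisson variables with mean $m\ge T/(2d)\ge1$. Let $A'$ be an independent copy of $A$. Each $A_f-A_f'$ has second moment $2m$ and fourth moment at most $14m^2$, so Hölder's inequality gives $\mathbb E|A_f-A'_f|\ge\frac34\sqrt m$. Conditioning on the signs and applying Jensen's inequality,
$$\mathbb E\|A\|\ge\tfrac12\mathbb E\|A-A'\|\ge\tfrac38\sqrt m\;\mathbb E\|\chi\|\ge d\sqrt T/120.\tag{10}$$

***Step 3: Choice of $T$.*** Take $T=\lfloor(480\varepsilon)^{-2}\rfloor$. If $T\ge2d$, then (9) and (10) give $D\ge\sqrt{dT}/1920\ge c\sqrt d/\varepsilon$. Otherwise $\sqrt d/\varepsilon\le Cd$. In both cases $D\ge d$, since every route has $d$ hops. The claim follows. ∎

## Appendix D: Proof of Lemma 5

For $v\in f$ and $0\le j<L$, let $c_{fvj}=(o_{h(f,v)}/M)^j\in[0,1]$, with $c_{fv0}=1$. Call a nonnegative vector $x$ *$v$-balanced* if
$$\Big|\sum_{f\ni v}(x_f-\lambda_f)c_{fvj}\Big|\le\varepsilon/20\quad\text{for all }0\le j<L .$$

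***Step 1: Balanced rates give a flat load.*** Let $K$ be the convolution of $L+1$ uniform densities on $[0,M]$. Then $\|K^{(j)}\|_1\le(2/M)^j$ for $j\le L$. For $0\le o\le M$, Taylor's formula gives
$$\Big|K(t-o)-\sum_{j<L}\frac{(-o)^j}{j!}K^{(j)}(t)\Big|\le r(t):=\frac{M^{L-1}}{(L-1)!}\int_0^M|K^{(L)}(t-u)|\,du ,$$
and $\|r\|_1\le2^L/(L-1)!\le\varepsilon/100$. Suppose that $x(s)$ is $v$-balanced for every real $s$. Writing $x=\lambda+(x-\lambda)$, we obtain for every $t$
$$\sum_{f\ni v}\int x_f(s)K(t-s-o_{h(f,v)})\,ds\le\rho_v+\frac{e^2\varepsilon}{20}+3\|r\|_1\le1-\frac\varepsilon2.\tag{11}$$

***Step 2: A virtual network with balanced rates.*** Let the $y_{vj}$ be independent centered Gaussian variables with standard deviation $B=L/\varepsilon$. Put
$$S_f=\sum_{v\in f}\sum_{j<L}c_{fvj}y_{vj},\qquad z_f=2Z+\max\{-Z,\min\{S_f,Z\}\}.$$
Then $Z\le z_f\le3Z$. Since $\operatorname{Var}S_f\le dLB^2=Z^2/L^3$, the event $E_f=\{|S_f|\ge Z\}$ has negligible probability.

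The function $F_q$ is bounded and Lipschitz. Gaussian integration by parts in $y_{vj}$ gives
$$\mathbb E\Big[\sum_{e\ni v}\Big(\frac{q_e}{z_e}-\lambda_e\Big)c_{evj}(1-\mathbf 1_{E_e})\,\Big|\,Q=q\Big]=\frac{\mathbb E[y_{vj}\mid Q=q]}{B^2}.$$
Therefore
$$\Big|\sum_{e\ni v}(\phi_e(q)-\lambda_e)c_{evj}\Big|\le\frac\varepsilon{40}+\mathbb E[\Gamma(q,y)\mid Q=q],$$
where
$$\Gamma(q,y)=\Big(\frac{|y_{vj}|}{B^2}-\frac\varepsilon{40}\Big)^++\sum_{e\ni v}\Big(\frac{q_e}{z_e}+\lambda_e\Big)\mathbf 1_{E_e}.$$
The expectation of $\Gamma(Q,y)$ is negligible. Indeed, $y_{vj}/B^2$ has standard deviation $\varepsilon/L$, while $\mathbb E[Q_e/z_e\mid y]=\lambda_e$ and $\sum_{e\ni v}\lambda_e\le1$.

The posterior given $q+\mathbf 1_f$ has density $z_f/\mathbb E[z_f\mid Q=q]\le3$ relative to the posterior given $q$. Also $\Gamma(q+\mathbf 1_f,y)\le\Gamma(q,y)+\mathbf 1_{E_f}$. Call a state $q$ *good for $f$* if $\phi(q)$ is $v$-balanced for every $v\in f$. Markov's inequality and a union bound over $v$ and $j$ show that $Q+\mathbf 1_f$ is good for $f$, except with negligible probability. By (1),
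$$\mathbb E\big[\phi_f(Q);\ Q\text{ is not good for }f\big]\le\eta\lambda_f.\tag{12}$$

***Step 3: The portions.*** Start this virtual network from $\pi$. Feed it with the packets of the frame, followed by fictitious Poisson arrivals, so that it is stationary. Let $\mathcal A$ denote the arrivals of the frame. For a packet $a$ of flow $f$ arriving at time $t_a$, and for $t_a\le s\le t_a+L^2Z$, set
$$g_a(s)=\mathbb E\Big[\frac{\phi_f(Q(s))}{Q_f(s)};\ a\text{ is present at }s\text{ and }Q(s)\text{ is good for }f\ \Big|\ \mathcal A\Big].$$
Set $g_a=0$ elsewhere. Let $p_a(s)$ be $\int_s^{s+1}g_a*K$, rounded down to a multiple of $2^{-L^2}$. The choice of $W$ gives the stated support and property 1.

For property 2, fix $v$. Consider the vector that equals $\phi(Q(s))$ when this is $v$-balanced, and equals $\lambda$ otherwise. Let $x(s)$ be its conditional expectation given $\mathcal A$, and put $x(s)=\lambda$ for $s<0$. By convexity, $x(s)$ is $v$-balanced. For each $f\ni v$, the sum of $g_a(s)$ over the packets of $f$ is at most $x_f(s)$. Integrating (11) over one slot proves the claim.

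For property 3, first omit the condition that $Q(s)$ is good. Then $\int g_a$ is the conditional probability that job $a$ departs within time $L^2Z$. Its departure rate is at least $1/(3Z)$, so this probability lies in $[1-e^{-L^2/3},1]$. By (12), restoring the condition removes an expected total of at most $\eta\lambda_fT$ from flow $f$. Rounding down removes at most $2W2^{-L^2}$ per packet, which is negligible. ∎

## Appendix E: Proof of Lemma 6

We use the following theorem of Bansal, Dadush, Garg and Lovett [15]. For any vectors $u_1,\dots,u_m$ of Euclidean norm at most $r$, there are random signs $\chi_k$ such that
$$\mathbb E\exp\Big\langle\theta,\sum_k\chi_ku_k\Big\rangle\le\exp(Cr^2|\theta|^2)\quad\text{for all }\theta.\tag{13}$$
Multiplying all signs by one independent uniform sign, we may assume that each has mean zero.

***Step 1: Rounding with several options.*** Suppose that each of finitely many items has a distribution, with dyadic probabilities, over vectors of norm at most $r$. We claim that one vector per item can be chosen with these marginals, so that the sum minus its mean satisfies the bound in (13).

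Suppose that all probabilities are multiples of $2^{-n}$, where $n\ge1$. Within each item, pair the options with odd numerators. Apply (13) to the vectors $2^{-n}(u-u')$, one for each pair. Move mass $2^{-n}$ within each pair according to its sign. The probabilities keep their means and become multiples of $2^{-(n-1)}$. Repeat until they are integers. The conditional bounds multiply, and $\sum_n4^{1-n}<\infty$ proves the claim.

***Step 2: Choosing the reservations.*** Process the batches in order. Within a batch, process the levels $i=i_1,\dots,i_0$.

At level $i_1$, the items are packets. Packet $a$ chooses start slot $s$ with probability $p_a(s)$, and is diverted with the remaining probability. At a level $i<i_1$, the items are the level-$i$ segments of the remaining packets, and each chooses a uniform jitter.

The *level-$i$ time* of a hop is its nominal time without the jitters of the levels below $i$. The vector of an option has a coordinate for each link $v$ and each dyadic interval $J$ of length at most $W$. This coordinate is $1$ if the item crosses $v$ at a level-$i$ time in $J$, and $0$ otherwise. Diversion corresponds to the zero vector. By (3), the squared norms are at most $3L2^i$. At each level, apply Step 1 to all items of the batch.

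***Step 3: Bounding the counts.*** Let $Y_i(v,I)$ count the level-$i$ times at link $v$ in an interval $I$, with $|I|\le W$. Such an interval is a disjoint union of at most $6L$ dyadic intervals, and at most three batches contribute to it. By Step 1, the total rounding error $e_i(v,I)$ at level $i$ exceeds $\sigma_i$ with probability at most
$$3\exp\big(-c\,\sigma_i^2/(2^iL^2)\big),$$
which is negligible. This holds conditionally on the arrivals.

Lemma 5 gives $Y_{i_1}(v,I)\le(1-\varepsilon/2)|I|+e_{i_1}(v,I)$. For $i<i_1$,
$$Y_i(v,I)=\sum_{t\in I}\frac{Y_{i+1}(v,(t-w_i,t])}{w_i}+e_i(v,I).$$
Fix $v$ and $b$. Except with negligible probability, $e_i(v,I)\le\sigma_i$ for all levels $i$ and all such intervals in $[(b-2)W,(b+3)W)$. Recall that $\sigma_{i+1}/w_i\le\varepsilon/L^2$, that $i_1-i_0\le L$, and that $\sum_iw_i\le W$. Downward induction on $i$ then gives
$$Y_{i_0}(v,I)\le(1-\varepsilon/4)|I|+\sigma\tag{14}$$
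for all such intervals in $[(b-1)W,(b+3)W)$.

***Step 4: Removing violations.*** Divert every packet that has a nominal time at some link $v$ in an interval $I$, with $|I|\le W$, for which (14) fails. For a packet of batch $b$, the relevant intervals lie in $[(b-1)W,(b+3)W)$. They involve only batches up to $b+2$, which proves property 1. Step 3 and a union bound over the route prove property 3.

The remaining packets satisfy (14) on every interval of length at most $W$. Since $\varepsilon W/4\ge\sigma$, an interval of length $W$ contains at most $W$ of their nominal times. Splitting a longer interval into such pieces and one remainder proves property 2. ∎

## Appendix F: Proof of Theorem 2

***Step 1: Reserved packets.*** The arrivals up to time $t$ on the clock of frame $k$ are known by real time $kT+t+2W$. The decisions for batch $b$ are therefore available at real time $kT+(b+6)W$. This is when its earliest possible slot is executed, so the policy is causal.

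Consider one link, and suppose that packets are available at their nominal times. If a packet with nominal time $t$ is carried in slot $t'$, during a busy period that began at $s$, then Lemma 6 gives $t'-s+1\le t-s+1+\sigma$. Thus the packet has crossed by time $t+\delta$. By (2) and induction on time, every packet is indeed available at each of its nominal times.

A reserved packet of batch $b$ arrives no earlier than $kT+bW$ and leaves by $kT+(b+8)W$. Its delay is at most $8W$. Frame $k$ uses only the real slots in $[kT+6W,(k+1)T+5W)$. The following $W\ge d$ slots are free, and they suffice to deliver any link-disjoint set of diverted packets.

***Step 2: Diverted packets.*** Let $a_v$ count the diverted packets of one frame whose routes contain $v$. The vectors $(a_v)$ are independent and identically distributed across frames. Lemmas 5 and 6 give $\mathbb Ea_v\le\eta\rho_vT$. Moreover, $a_v$ is at most the number $N_v$ of all arrivals using $v$, which is Poisson with mean $\rho_vT$. Splitting according to whether $N_v\le\eta^{-1/2}$,
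$$\mathbb Ea_v^2\le\eta^{-1/2}\,\mathbb Ea_v+\eta^{1/2}\,\mathbb EN_v^3\le6\eta^{1/2}\rho_vT^3 .$$
Since $\sum_v\rho_v\le d\Lambda$ and $L$ is large, we have $\mathbb Ea_v\le1/(2d)$ and $\sum_v\mathbb Ea_v^2\le\Lambda$.

Let $r^k$ count the diverted packets of frames $0,\dots,k$ that remain after the free slots of frame $k$. Let $r_v^k$ count those using $v$. Let $s_v\in\{0,1\}$ indicate whether $v$ was used in these slots. Then $r^{k-1}_v+a_v=r_v^k+s_v$. By maximality, $\sum_vr_v^ks_v\ge r^k$. Squaring, summing over $v$, and using independence, we obtain
$$\mathbb E\sum_v(r_v^k)^2+2\,\mathbb Er^k\le\mathbb E\sum_v(r_v^{k-1})^2+\mathbb Er^{k-1}+\Lambda .$$
Summing over $k$ shows that the long-run average of $\mathbb Er^k$ is at most $\Lambda$.

A diverted packet spends at most $2T$ slots in the network up to the end of its first free period. It spends a further $T$ slots each time it is counted in some $r^k$. An expected $\eta\Lambda T$ packets or fewer are diverted per frame. Diverted packets therefore contribute at most $1+2\eta T\le2$ to $D$. Hence $D\le8W+3$, and (3) completes the proof. ∎
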